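\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Gor}{Gor}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\cact}{cr}
\DeclareMathOperator{\rk}{rank}

\title{The Dimension of the Gorenstein Locus and the Cactus Rank of a General Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

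\begin{document}
\maketitle

\begin{abstract}
We study the number of parameters in families of Artinian Gorenstein (AG) algebras that need not be homogeneous. On a smooth variety of dimension $r\ge3$, the Gorenstein locus of the Hilbert scheme of $n$ points has dimension at most $(2^{r-1}-1)n$, and this bound is asymptotically sharp for every such $r$ (Theorem~\ref{globalthm}). For $r\ge4$ the error term has exact order $n^{1-1/r}$ (Theorem~\ref{errorthm}). We also bound the dimension of the family of AG algebras with any given symmetric decomposition (Theorem~\ref{decompthm}), and we find the sharp asymptotic constant for algebras of any bounded type.

These results determine the cactus rank of a general form asymptotically. In degree $d$ and $r+1\ge4$ variables it is at least $\binom{d+r}{r}/2^{r-1}$, which matches the upper bound of Bernardi and Ranestad as $d\to\infty$. More generally, on every smooth projective variety of dimension $r\ge 3$ with an ample line bundle $L$, both the generic and the maximal cactus rank are asymptotic to $h^0(L^d)/2^{r-1}$ (Theorem~\ref{cactusthm}). The results hold in all characteristics. We end with some open questions.
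\end{abstract}

\tableofcontents

\section{Families of Artinian Gorenstein algebras of given length.}\label{introsec}

Let $\kk$ be an algebraically closed field of any characteristic, and fix $r\ge2$. The power series ring $R=\kk\{x_1,\ldots,x_r\}$, with maximal ideal $\m$, acts by contraction on the divided power algebra $\DD=\kk_{DP}[X_1,\ldots,X_r]$. By Macaulay duality, the Artinian Gorenstein (AG) quotients of $R$ are the algebras $R/\Ann f$ with $0\ne f\in\DD$. The Hilbert function of such an algebra is a sum of symmetric sequences $H(0),H(1),\ldots$, which form its \emph{symmetric decomposition} \cite{I3,IM}. A.~Iarrobino and P.~Macias Marques ask in \cite[\S2.5]{IM} for a bound on the dimension of the family of AG algebras with a given decomposition, noting that answers are known for $r=2$. Behind this lies a basic problem.

\medskip\noindent
\textbf{Question 1.} On how many parameters can a family of AG quotients of $R$ of length $n$ depend? What is the dimension of the Gorenstein locus $\Hilb^n_{\Gor}(\mathbb A^r)$ of the Hilbert scheme of points?

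\medskip
For $r=2$, the quotients of $R$ of length $n$ form a family of dimension $n-1$, by work of J.~Brian\c{c}on and Iarrobino \cite{Bri,I1}. They also showed that for $r\ge3$ the dimension of the whole Hilbert scheme has order $n^{2-2/r}$ \cite{BI}. The Gorenstein locus is irreducible of dimension $rn$ for $r\le3$, and also for $n\le13$ under mild restrictions on the characteristic; see \cite{CJN} and the survey \cite{Je}. For $r\ge4$ it is reducible when $n$ is large, because Iarrobino's compressed algebras \cite{I2} form larger families. Dimensions of families with a fixed decomposition are studied, with applications to cubic forms, in \cite{BJMR}. We know of no earlier determination of the growth of $\dim\Hilb^n_{\Gor}(\mathbb A^r)$ for any $r\ge4$.

We show that asymptotically no family is larger than that of the compressed algebras. For every $r\ge3$,
\begin{equation}\label{intro1eq}
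\dim\Hilb^n_{\Gor}(\mathbb A^r)\le(2^{r-1}-1)n,\qquad
\lim_{n\to\infty}\frac{\dim\Hilb^n_{\Gor}(\mathbb A^r)}{n}=2^{r-1}-1 .
\end{equation}
The same holds for schemes of type at most $\tau$, with the constant $(1+\tau^{1/(r-1)})^{r-1}-\tau$ (Theorem~\ref{globalthm}). Theorem~\ref{decompthm} gives a bound of the kind asked for in \cite{IM}, valid for all $r$ and all decompositions.

Much of the recent interest in symmetric decompositions comes from a second problem. The \emph{cactus rank}, or scheme length, of a form is the least length of a finite scheme apolar to it \cite{IK,BB,RS}.

\medskip\noindent
\textbf{Question 2.} What is the cactus rank $\cact(r,d)$ of a general form of degree $d$ in $r+1$ variables?

\medskip
For reduced schemes the answer is the theorem of J.~Alexander and A.~Hirschowitz \cite{AH1}: apart from a list of exceptions one needs $\lceil\binom{d+r}{r}/(r+1)\rceil$ points. A.~Bernardi and K.~Ranestad \cite{BR} discovered that non-reduced schemes can be much shorter. They proved the upper bound in
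\begin{equation}\label{knowneq}
\binom{r+\lfloor d/2\rfloor}{r}\ \le\ \cact(r,d)\ \le\ N(r,d):=\binom{r+\lfloor d/2\rfloor}{r}+\binom{r+\lceil d/2\rceil-1}{r}.
\end{equation}
The lower bound is the rank of the middle catalecticant matrix \cite{IK}. The two bounds differ by a factor that tends to two as $d\to\infty$. We close this gap: for $r\ge3$,
\begin{equation}\label{intro2eq}
\cact(r,d)\ \ge\ \frac1{2^{r-1}}\binom{d+r}{r},\qquad\text{hence}\qquad
\cact(r,d)=\frac{d^{\,r}}{2^{r-1}\,r!}+O(d^{\,r-1}).
\end{equation}
The constant $2^{r-1}$ is not special to projective space. It governs the cactus rank on every smooth polarized variety of dimension $r$, just as $r+1$ governs the ordinary rank (Theorem~\ref{cactusthm}). We also check that $\cact(r,d)\sim N(r,d)$ when $d\ge2$ is fixed and $r\to\infty$ (Theorem~\ref{manythm}). We do not determine the exact value of $\cact(r,d)$.

Our method rests on two facts. Tangent vectors to a family of dual generators are annihilated by $I^2$, where $I=\Ann f$. Squaring an ideal in $m$ variables multiplies its colength by at most $2^m$. Together these give the constant $2^r$, which is twice too large. We recover the factor two in two ways: from the symmetry of the sequences $H(a)$, and by building $f$ from its derivative $x\circ f$, which involves ideals in only $r-1$ variables.

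\subsubsection*{Brief Outline.}
Section~\ref{tangentsec} sets up the parameter spaces. Section~\ref{decompsec} treats a fixed symmetric decomposition. Sections~\ref{productsec} and~\ref{slicesec} prove \eqref{intro1eq} for arbitrary type, and Section~\ref{errorsec} treats the error term. Sections~\ref{polarizedsec} to~\ref{manysec} concern the cactus rank, and Section~\ref{questionsec} lists open problems.

\subsection{Dual generators and their tangent spaces.}\label{tangentsec}

We write $\col(K)$ for the colength of an ideal, or of a submodule of a free module. The \emph{type} of an Artinian local algebra is the dimension of its socle, so AG algebras are those of type one. All parameter spaces carry their reduced structure.

\begin{definition}\label{Ydef}
Fix $\tau\ge1$. A tuple $f=(f_1,\ldots,f_\tau)\in\DD^\tau$ defines a linear functional $\langle h,f\rangle=\sum_i(h_i\circ f_i)(0)$ on $R^\tau$. We set
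\[
M_f=\sum_iR\circ f_i,\qquad I_f=\Ann M_f,\qquad K_f=\Big\{h\in R^\tau\ \Big|\ \sum_ih_i\circ f_i=0\Big\},
\]
and $n(f)=\dim_\kk M_f$. We let $Y_n=\{f\in\DD^\tau\mid n(f)=n\}$. We denote by $\HH(n,\tau)$ the open subset of the punctual Hilbert scheme that parametrizes the quotients of $R$ of length $n$ and type at most $\tau$.
\end{definition}

By Macaulay duality, $M_f$ is the $\kk$-dual of $R/I_f$. Hence $\col(I_f)=\col(K_f)=n(f)$, and for $n\ge1$ the ideals $I_f$ with $f\in Y_n$ are exactly the points of $\HH(n,\tau)$. We will use a standard fact about determinantal varieties:
\begin{equation}\label{rankfact}
\parbox{0.85\textwidth}{a tangent vector at $b$ to a variety of bilinear forms of constant rank pairs the left kernel of $b$ with the right kernel of $b$ to zero.}
\end{equation}
For graded AG algebras, part (a) of the next lemma appears in \cite[Chapter 3]{IK}.

\begin{lemma}\label{tangentlem}
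Let $n\ge1$.
\begin{enumerate}[(a)]
\item The set $Y_n$ is locally closed in $(\DD_{<n})^\tau$. Every Zariski tangent vector $g$ to $Y_n$ at $f$ satisfies $\langle I_fK_f,g\rangle=0$.
\item We have $\dim\HH(n,\tau)=\dim Y_n-\tau n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n(f)=n$ then $\m^n\subset I_f$, so $f\in(\DD_{<n})^\tau$. For $f$ in this vector space, the bilinear form $b_f(u,h)=\langle uh,f\rangle$ on $R\times R^\tau$ factors through $R/\m^n\times(R/\m^n)^\tau$ and depends linearly on $f$. Its kernels are $I_f$ and $K_f$, so its rank is $n(f)$. Thus $Y_n$ is locally closed, and \eqref{rankfact} gives $b_g(I_f,K_f)=0$. This is (a).

The map $f\mapsto I_f$ is a surjective morphism $Y_n\to\HH(n,\tau)$. Its fibre over $I$ consists of the $\tau$-tuples that generate the inverse system $I^\perp$. This is a non-empty open subset of $(I^\perp)^\tau$, of dimension $\tau n$.
\end{proof}

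\subsection{A bound from the symmetric decomposition.}\label{decompsec}

In this section $\tau=1$. Let $A=R/I$, with $I=\Ann f$, have socle degree $j\ge2$, and let $S=\kk[x_1,\ldots,x_r]$. Write $h_i$ for the degree $i$ part of $h\in R$, and put $\m^v=R$ for $v\le0$. We recall the following from \cite[Theorem 1.5]{I3} and \cite[\S\S1.1, 1.2]{IM}. The spaces
\begin{equation}\label{Cdef}
\CC(a)_i=\{h_i\mid h\in\m^i,\ \m^{j+1-a-i}h\subset I\}
\end{equation}
define graded ideals $S=\CC(0)\supset\CC(1)\supset\cdots$. Let $H(a)$ be the Hilbert function of $\CC(a)/\CC(a+1)$. Then $H(A)=\sum_aH(a)$, and $H(a)_i=H(a)_{j-a-i}$ for all $i$. For a sequence $\mathcal D=(H(0),H(1),\ldots)$, let $\Gor_{\mathcal D}(R)$ be the family of AG quotients of $R$ with symmetric decomposition $\mathcal D$.

\begin{theorem}[\textsc{Families with a given decomposition}]\label{decompthm}
Let $\mathcal D$ be the symmetric decomposition of an AG quotient of $R$ of socle degree $j$ and length $n$. Then
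\begin{equation}\label{decompeq}
\dim\Gor_{\mathcal D}(R)\ \le\ \sum_{a\ge0}\ \sum_{p=0}^r\binom rp\sum_{2i\le j-a-p}H(a)_i\ -\ n\ \le\ (2^{r-1}-1)n .
\end{equation}
\end{theorem}

\begin{proof}
Let $Y_{\mathcal D}\subset\DD_{\le j}$ be the set of dual generators of these algebras. As in Lemma~\ref{tangentlem}(b), we have $\dim\Gor_{\mathcal D}(R)=\dim Y_{\mathcal D}-n$.

For $u,v\ge0$, restrict $b_f$ to $\m^u\times\m^v$. The left kernel is $N_{u,v}=\{h\in\m^u\mid\m^vh\subset I\}$ and the right kernel is $N_{v,u}$. By \eqref{Cdef} the rank is
\[
\sum_{i\ge u}\ \sum_{a\le j-v-i}H(a)_i .
\]
These ranks and $\mathcal D$ determine each other. So $Y_{\mathcal D}$ is locally closed, and \eqref{rankfact} applies to each of the restricted forms.

Let $g$ be a tangent vector to $Y_{\mathcal D}$ at $f$, of degree $e=j-a$ and with top degree form $g_e$. Suppose $u+v=e$, and let $h\in N_{u,v}$ and $h'\in N_{v,u}$. Then
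\[
0=\langle hh',g\rangle=\langle h_uh'_v,g_e\rangle .
\]
By \eqref{Cdef}, $h_u$ ranges over $\CC(a+1)_u$ and $h'_v$ ranges over $\CC(a+1)_v$. Hence $g_e$ is orthogonal to $\CC(a+1)^2$. Filtering the tangent space by degree, we obtain
\begin{equation}\label{Csquareeq}
\dim Y_{\mathcal D}\le\sum_{a=0}^j\dim_\kk\bigl(S/\CC(a+1)^2\bigr)_{j-a}.
\end{equation}

Let $J$ be a monomial initial ideal of $\CC(a+1)$. The initial ideal of $\CC(a+1)^2$ contains $J^2$. Every monomial is uniquely of the form $x^{2\alpha+\epsilon}$ with $\epsilon\in\{0,1\}^r$, and it lies in $J^2$ if $x^\alpha\in J$. Since $S/J$ has Hilbert function $H(0)+\cdots+H(a)$, the $a$-th summand of \eqref{Csquareeq} is at most
\[
\sum_{p=0}^r\binom rp\sum_{a'\le a}H(a')_{(j-a-p)/2}.
\]
Here terms with a negative or non-integral index are zero. Summing over $a$ and collecting the terms in each $H(a')$ gives the first inequality.

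Now fix $a$, and put $n_a=\sum_iH(a)_i$ and $s_p=\sum_{2i\le j-a-p}H(a)_i$. The symmetry of $H(a)$ gives $s_0+s_1=n_a$, and $s_p\le s_1\le n_a/2$ for $p\ge1$. Therefore
\[
\sum_p\binom rps_p\le n_a+(2^r-2)s_1\le2^{r-1}n_a .
\]
Summing over $a$ gives the second inequality.
\end{proof}

\begin{example}
(a) For compressed AG algebras, $H(0)_i=\dim_\kk S_i$ when $2i\le j$, and $H(a)=0$ for $a>0$. The triple sum in \eqref{decompeq} then counts the monomials of degree at most $j$. These algebras form a family of dimension $\binom{j+r}{r}-n$ \cite{I2}, so the first inequality is an equality for them, for all $r$ and $j$.

(b) Let $r=3$, and let $\mathcal D$ consist of $H(0)=(1,1,1,1,1,1,1)$, $H(1)=(0,1,2,2,1,0)$ and $H(2)=(0,1,0,1,0)$. The bound is $24+16+7-15=32$. The dimension found for this family in \cite[\S1.5]{IM} is $28$.
\end{example}

\subsection{The colength of a product.}\label{productsec}

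The next lemma is an analogue, for colengths, of B.~Teissier's Minkowski inequality for multiplicities \cite{Te}. The passage to monomial ideals goes back to C.~Lech \cite{Le}, and the volume estimate is the dual Brunn--Minkowski inequality of E.~Lutwak's theory \cite{Lu}.

\begin{lemma}\label{productlem}
Let $P=\kk\{y_1,\ldots,y_m\}$ with $m\ge1$.
\begin{enumerate}[(a)]
\item For ideals $J,J'\subset P$ of finite colength, $\col(JJ')^{1/m}\le\col(J)^{1/m}+\col(J')^{1/m}$.
\item If an ideal $J\subset P$ and a submodule $K\subset P^\tau$ both have colength $\ell$, then $\col(JK)\le(1+\tau^{1/m})^m\,\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Passing to initial ideals for a local monomial order preserves colength, and $\mathrm{in}(J)\,\mathrm{in}(J')\subset\mathrm{in}(JJ')$. So we may assume that $J$ and $J'$ are monomial. Let
\[
\Gamma(J)=\bigcup_{y^\alpha\in J}(\alpha+\mathbb R^m_{\ge0}).
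\]
The complement of $\Gamma(J)$ in $\mathbb R^m_{\ge0}$ has volume $\col(J)$. For a unit vector $\xi\in\mathbb R^m_{\ge0}$, put $\rho_J(\xi)=\min\{t\ge0\mid t\xi\in\Gamma(J)\}$. The complement is star-shaped with radial function $\rho_J$, so $\col(J)=\frac1m\int\rho_J^{\,m}\,d\xi$. Since $\Gamma(JJ')=\Gamma(J)+\Gamma(J')$, we have $\rho_{JJ'}\le\rho_J+\rho_{J'}$. The triangle inequality in $L^m$ now gives (a).

(b) Let $J_i$ be the ideal of $i$-th coordinates of those elements of $K$ whose first $i-1$ coordinates vanish, and put $\ell_i=\col(J_i)$. Then $\sum_i\ell_i=\ell$. The corresponding ideals for $JK$ contain $JJ_i$. By (a) and the concavity of $t\mapsto(\ell^{1/m}+t^{1/m})^m$,
\[
\col(JK)\le\sum_{i=1}^\tau(\ell^{1/m}+\ell_i^{1/m})^m\le\tau\bigl(\ell^{1/m}+(\ell/\tau)^{1/m}\bigr)^m=(1+\tau^{1/m})^m\ell .\qedhere
\]
\end{proof}

\subsection{The dimension of the locus of algebras of bounded type.}\label{slicesec}

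From now on we put
\[
\kappa=\kappa(r,\tau)=\bigl(1+\tau^{1/(r-1)}\bigr)^{r-1},\qquad\text{so that}\qquad\kappa(r,1)=2^{r-1}.
\]
Expanding the power, we see that
\begin{equation}\label{kappaeq}
\kappa-\tau\ge2^{r-1}-1\ge r\qquad\text{for }r\ge3 .
\end{equation}
The key step is to count the ways of recovering $f$ from one of its derivatives.

\begin{lemma}[\textsc{Integrating in one variable}]\label{slicelem}
Let $x\in R$ be a non-zero linear form, and let $1\le\ell\le n$. Consider the locally closed set
\[
Y_{n}(x,\ell)=\{f\in Y_n\mid n(x\circ f)=n-\ell\}
\]
and the morphism $\pi:Y_n(x,\ell)\to Y_{n-\ell}$, $f\mapsto x\circ f$. For $f\in Y_n(x,\ell)$, let $\bar I$ and $\bar K$ be the images of $I_f$ and $K_f$ in $P=R/(x)$ and in $P^\tau$. Then $\col(\bar I)=\col(\bar K)=\ell$, and the fibre of $\pi$ has dimension at most $\col(\bar I\bar K)$ at $f$. In particular,
\[
\dim Y_n(x,\ell)\le\dim Y_{n-\ell}+\kappa\ell .
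\]
\end{lemma}

\begin{proof}
We have $M_{x\circ f}=x\circ M_f$, so multiplication by $x$ has corank $\ell$ on $M_f\cong R^\tau/K_f$. It has the same corank on the dual space $R/I_f$. The two cokernels are $P^\tau/\bar K$ and $P/\bar I$, which proves the claim about colengths.

Let $g$ be a tangent vector at $f$ to the fibre of $\pi$. Since $\pi$ is the restriction of a linear map, $x\circ g=0$; that is, $g$ vanishes on $xR^\tau$. By Lemma~\ref{tangentlem}(a) it also vanishes on $I_fK_f$. Hence $g$ is a linear functional on $P^\tau/\bar I\bar K$, and this bounds the dimension of the fibre. The last statement follows from Lemma~\ref{productlem}(b) with $m=r-1$.
\end{proof}

\begin{theorem}[\textsc{Local algebras of bounded type}]\label{localthm}
For all $r\ge2$ and $n,\tau\ge1$,
\[
\dim Y_n\le\kappa(n-1)+\tau\qquad\text{and}\qquad\dim\HH(n,\tau)\le(\kappa-\tau)(n-1).
\]
In particular, the AG quotients of $R$ of length $n$ form a family of dimension at most $(2^{r-1}-1)(n-1)$.
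\end{theorem}

\begin{proof}
The set $Y_1$ consists of the non-zero tuples of constants, and has dimension $\tau$. Let $n\ge2$ and $f\in Y_n$. Some $f_i$ is not constant, so $x_v\circ f\ne0$ for some variable $x_v$. Also $x_v\circ M_f\ne M_f$, since $x_v$ acts nilpotently. Thus $Y_n$ is the union of the finitely many sets $Y_n(x_v,\ell)$ with $1\le v\le r$ and $1\le\ell\le n-1$. By Lemma~\ref{slicelem} and induction on $n$, each of these has dimension at most $\kappa(n-\ell-1)+\tau+\kappa\ell$. This proves the first bound, and Lemma~\ref{tangentlem}(b) gives the second.
\end{proof}

\begin{remark}
For $r=2$ we have $\kappa-\tau=1$ for every $\tau$, so we recover the bound $n-1$ of \cite{Bri,I1}. For $r\ge3$ the constant $\kappa-\tau$ grows like $(r-1)\tau^{(r-2)/(r-1)}$. When $\tau$ has order $n^{1-1/r}$, the bound therefore has the order $n^{2-2/r}$ found in \cite{BI}.
\end{remark}

To see that the constant is sharp we use the count behind compressed algebras \cite{I2}. Let $\theta=\tau^{1/(r-1)}$. For $j\ge0$, put
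\begin{equation}\label{lambdaeq}
t=\Big\lfloor\frac{\theta j}{1+\theta}\Big\rfloor,\qquad\lambda_j=\binom{t+r}{r}+\tau\binom{j-t-1+r}{r}.
\end{equation}
For $\tau=1$ this is the number $N(r,j)$ of \eqref{knowneq}.

\begin{lemma}\label{lambdalem}
Every $f\in(\DD_{\le j})^\tau$ has $n(f)\le\lambda_j$. For fixed $r$ and $\tau$,
\[
\lambda_j=\frac\tau\kappa\binom{j+r}{r}+O(j^{r-1}).
\]
\end{lemma}

\begin{proof}
The space $M_f$ is spanned by the derivatives $x^\alpha\circ f_i$. Those with $|\alpha|\ge j-t$ lie in $\DD_{\le t}$, and there are $\tau\binom{j-t-1+r}{r}$ others. This gives the bound. The coefficient of $j^r/r!$ in $\lambda_j$ is $(\theta^r+\tau)/(1+\theta)^r$. It equals $\tau/\kappa$, because $\theta^r=\tau\theta$.
\end{proof}

For a smooth quasi-projective variety $X$, let $\Hilb^n_\tau(X)$ be the open subset of $\Hilb^n(X)$ where all local rings have type at most $\tau$. Thus $\Hilb^n_1(X)=\Hilb^n_{\Gor}(X)$.

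\begin{theorem}[\textsc{Dimension of the locus of bounded type}]\label{globalthm}
Let $X$ be a smooth quasi-projective variety of dimension $r\ge3$, and let $\tau\ge1$. There is a constant $c'$, depending only on $r$ and $\tau$, such that for all $n\ge1$
\[
(\kappa-\tau)n-c'n^{1-1/r}\ \le\ \dim\Hilb^n_\tau(X)\ \le\ (\kappa-\tau)n .
\]
In particular \eqref{intro1eq} holds.
\end{theorem}

\begin{proof}
Consider the schemes with $s$ points of support, of lengths $n_1,\ldots,n_s$. Those with a fixed support form a product of spaces $\HH(n_i,\tau)$. So this stratum has dimension at most
\begin{equation}\label{stratumeq}
\sum_{i=1}^s\bigl(r+\dim\HH(n_i,\tau)\bigr).
\end{equation}
By Theorem~\ref{localthm} and \eqref{kappaeq}, the $i$-th term is at most $(\kappa-\tau)n_i$. This proves the upper bound.

For the lower bound we may assume that $n$ is large. Let $j$ be maximal with $\lambda_j\le n$, so that $n-\lambda_j=O(n^{1-1/r})$. By Lemma~\ref{lambdalem}, the space $(\DD_{\le j})^\tau$ is covered by the sets $Y_{n'}$ with $n'\le\lambda_j$. One of them therefore has dimension at least $\tau\binom{j+r}{r}$. For this $n'$,
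\[
\dim\HH(n',\tau)\ge\tau\binom{j+r}{r}-\tau\lambda_j=(\kappa-\tau)n-O(n^{1-1/r}).
\]
Place these schemes at one point of $X$, and add $n-n'$ fixed reduced points elsewhere.
\end{proof}

\subsection{The error term and the largest components.}\label{errorsec}

In this section $\tau=1$. For $r=3$ the upper bound in Theorem~\ref{globalthm} is attained by reduced schemes. For $r\ge4$ we show that it is never attained, and that the lower bound has an error term of the right order.

\begin{lemma}\label{refinelem}
\begin{enumerate}[(a)]
\item There is a constant $c_0$, depending only on $r$, such that for every quotient $A$ of $R$ of length $n$, a general linear form $x$ satisfies $\dim_\kk A/xA\le c_0n^{1-1/r}$.
\item If $m\ge2$ and $J\subset\kk\{y_1,\ldots,y_m\}$ has colength $\ell\ge1$, then $\col(J^2)\le2^m\ell-\ell^{1-1/m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $A^*$ be the associated graded algebra, and let $h_i$ and $\bar h_i$ be the Hilbert functions of $A^*$ and $A^*/xA^*$. Then $\dim_\kk A/xA\le\sum_i\bar h_i$. For $i\ge1$, write the Macaulay expansion of $h_i$ as
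\[
h_i=\sum_{t=1}^iT_t,\qquad T_t=\binom{b_t+t}{t},\qquad r-1\ge b_i\ge\cdots\ge b_1\ge-1 .
\]
M.~Green's hyperplane restriction theorem \cite[Theorem 4.2.12]{BH} states that $\bar h_i\le\sum_t\binom{b_t+t-1}{t}$, where terms with $b_t\le0$ are zero.

Put $u=\lceil i/2\rceil$. A term of Green's bound with $t>u$ is at most $2rT_t/i$. The terms with $t\le u$ have sum at most $\binom{b_u+u}{u}=T_u$. Moreover $T_u\le2h_i/i$, because $T_u\le T_{u+1}\le\cdots\le T_i$. Hence $\bar h_i\le(2r+2)h_i/i$. Using this for $i>q$ and the trivial bound for $i\le q$, we get
\[
\dim_\kk A/xA\le\binom{q+r-1}{r-1}+\frac{(2r+2)n}{q}.
\]
Now take $q=\lceil n^{1/r}\rceil$.

(b) We may assume that $J$ is monomial. By the Loomis--Whitney inequality \cite{LW}, some coordinate projection of the set of standard monomials has at least $\ell^{1-1/m}$ elements. After renumbering, at least $\ell^{1-1/m}$ standard monomials are not divisible by $y_1$. For $\beta\in\mathbb N^{m-1}$, let $\eta(\beta)$ be the least $t$ with $y^\beta y_m^t\in J$. Then $\sum_\beta\eta(\beta)=\ell$ and $\sum_{\beta_1=0}\eta(\beta)\ge\ell^{1-1/m}$. For $\epsilon\in\{0,1\}^{m-1}$, the corresponding function for $J^2$ is at most $\eta(\beta)+\eta(\beta+\epsilon)$ at $2\beta+\epsilon$. The sum of this over $\beta$ is at most $2\ell$ for every $\epsilon$, and at most $2\ell-\ell^{1-1/m}$ for $\epsilon=(1,0,\ldots,0)$. Summing over $\epsilon$ gives (b).
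\end{proof}

\begin{theorem}[\textsc{Order of the error term}]\label{errorthm}
Let $r\ge4$. There are constants $c,c''>0$, depending only on $r$, such that for all $n\ge1$
\begin{equation}\label{losseq}
r+\dim Y_n\le2^{r-1}n-c\,n^{1-1/r},
\end{equation}
and such that the following hold for every smooth quasi-projective variety $X$ of dimension $r$.
\begin{enumerate}[(a)]
\item We have $\dim\Hilb^n_{\Gor}(X)\le(2^{r-1}-1)n-c\,n^{1-1/r}$.
\item The general member of a component of $\Hilb^n_{\Gor}(X)$ of maximal dimension has a point of length at least $c''n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $m=r-1$, $c_1=c_0^{-1/m}$ and $L(n)=2^mn-\dim Y_n$, so that $L(0)=0$. We first show by induction that $L(n)\ge c_1n^{1-1/r}$.

Let $Y$ be a component of $Y_n$ of maximal dimension, and choose $x$ as in Lemma~\ref{refinelem}(a) for one of its points. The function $n(x\circ f)$ is lower semicontinuous. So a dense subset of $Y$ lies in some $Y_n(x,\ell)$ with $1\le\ell\le c_0n^{1-1/r}$. Here $\bar K=\bar I$, as $\tau=1$. By Lemmas~\ref{slicelem} and~\ref{refinelem}(b),
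\[
L(n)\ge L(n-\ell)+\ell\cdot\ell^{-1/m}\ge c_1(n-\ell)n^{-1/r}+c_1\ell\,n^{-1/r}=c_1n^{1-1/r}.
\]
Theorem~\ref{localthm} also gives $L(n)\ge2^{r-1}-1\ge r+1$, so $L(n)-r\ge L(n)/(r+1)$. This proves \eqref{losseq} with $c=c_1/(r+1)$.

By \eqref{stratumeq}, the stratum with local lengths $n_1,\ldots,n_s$ has dimension at most
\[
(2^{r-1}-1)n-c\sum_in_i^{1-1/r}.
\]
Also $\sum_in_i^{1-1/r}\ge n\,(\max_in_i)^{-1/r}\ge n^{1-1/r}$, which gives (a). For a stratum of maximal dimension, Theorem~\ref{globalthm} forces $c\sum_in_i^{1-1/r}\le c'n^{1-1/r}$. Hence $\max_in_i\ge(c/c')^rn$.
\end{proof}

\section{The generic cactus rank.}\label{cactussec}

\subsection{Smooth polarized varieties.}\label{polarizedsec}

We treat $\tau$ functionals at once. The case $\tau=1$ is the usual cactus rank.

\begin{definition}
Let $X$ be a smooth irreducible projective variety, $L$ a line bundle on $X$, and $V=H^0(X,L)$. The \emph{cactus rank} $\cact(\phi)$ of $\phi=(\phi_1,\ldots,\phi_\tau)\in(V^*)^\tau$ is the least length of a finite subscheme $Z\subset X$ such that every $\phi_i$ vanishes on $H^0(X,\mathcal I_Z\otimes L)$. We call such a $Z$ \emph{apolar} to $\phi$. The \emph{generic cactus rank} $\cact_\tau^{\rm gen}(X,L)$ is the least $n$ for which $\{\phi\mid\cact(\phi)\le n\}$ is dense. We denote the largest value of $\cact(\phi)$ by $\cact_\tau^{\max}(X,L)$.
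\end{definition}

For $X=\PP^r$ and $L=\mathcal O(d)$, the space $V^*$ consists of the divided power forms of degree $d$ in $r+1$ variables, and $\cact(r,d)=\cact_1^{\rm gen}(\PP^r,\mathcal O(d))$.

Let $r=\dim X$. Cover $X$ by finitely many affine open sets $U$, each with \'etale coordinates and a trivialization of $L$. For $p\in U$, Taylor expansion at $p$ is a linear map $V\to R$ whose coefficients are regular functions of $p$. Composing it with the entries of $f\in\DD^\tau$ gives a tuple $\phi_{p,f}\in(V^*)^\tau$.

\begin{lemma}\label{paramlem}
We have $\cact(\phi)\le n$ if and only if
\begin{equation}\label{sumeq}
\phi=\sum_{i=1}^s\phi_{p_i,f^{(i)}},\qquad f^{(i)}\in Y_{n_i},\quad n_i\ge1,\quad\sum_in_i\le n .
\end{equation}
For fixed $n_1,\ldots,n_s$, these sums form a constructible set of dimension at most $\sum_i(r+\dim Y_{n_i})$.
\end{lemma}

\begin{proof}
The tuple $\phi_{p,f}$ is apolar to the scheme of length $n(f)$ defined at $p$ by $I_f$. So a sum \eqref{sumeq} is apolar to the union of these schemes, which has length at most $n$.

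Conversely, let $Z$ be apolar to $\phi$. Each entry of $\phi$ factors through the image of $V$ in $H^0(L|_Z)$, and so extends to a functional on $H^0(L|_Z)\cong\bigoplus_p\mathcal O_{Z,p}$. At each $p$ we obtain a tuple $f\in\DD^\tau$ such that $R/I_f$ is a quotient of $\mathcal O_{Z,p}$. Discarding the zero tuples gives \eqref{sumeq}.

Finally, the sums in question are the images of finitely many morphisms $\prod_i(U_i\times Y_{n_i})\to(V^*)^\tau$.
\end{proof}

For the upper bound we need the asymptotic vanishing theorem of Alexander and Hirschowitz \cite[Theorem 1.1]{AH2}, which holds in every characteristic in the following form. \emph{Let $X$ be an integral projective variety of dimension at least two, $L$ an ample line bundle, and $\mu\ge1$. There is a $d_0$ such that, for all $d\ge d_0$ and every general union $W$ of any number of fat points of multiplicity at most $\mu$, the map $H^0(X,L^d)\to H^0(W,L^d|_W)$ has maximal rank.}

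\begin{theorem}[\textsc{Asymptotic cactus rank}]\label{cactusthm}
Let $X$ be a smooth irreducible projective variety of dimension $r\ge3$, and let $\tau\ge1$.
\begin{enumerate}[(a)]
\item For every line bundle $L$ we have $\cact_\tau^{\rm gen}(X,L)\ge\frac\tau\kappa\,h^0(X,L)$.
\item If $L$ is ample, then
\[
\lim_{d\to\infty}\frac{\cact_\tau^{\rm gen}(X,L^d)}{h^0(X,L^d)}=\lim_{d\to\infty}\frac{\cact_\tau^{\max}(X,L^d)}{h^0(X,L^d)}=\frac\tau\kappa .
\]
\end{enumerate}
For $\tau=1$ the constant is $1/2^{r-1}$.
\end{theorem}

\begin{proof}
(a) By Theorem~\ref{localthm} and \eqref{kappaeq}, we have $r+\dim Y_{n_i}\le\kappa n_i$. So by Lemma~\ref{paramlem} the tuples of cactus rank at most $n$ form a set of dimension at most $\kappa n$. If this set is dense, then $\kappa n\ge\tau h^0(X,L)$.

(b) Fix $j$. Let $W$ be a union of $s=\lceil h^0(X,L^d)/\binom{j+r}{r}\rceil$ general fat points of multiplicity $j+1$. For large $d$, the vanishing theorem shows that $H^0(X,L^d)\to H^0(W,L^d|_W)$ is injective. Hence \emph{every} $\phi$ is a sum of $s$ tuples $\phi_{p_i,f^{(i)}}$ with $f^{(i)}\in(\DD_{\le j})^\tau$. By Lemmas~\ref{lambdalem} and~\ref{paramlem}, $\cact(\phi)\le s\lambda_j$. Therefore
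\[
\limsup_{d\to\infty}\frac{\cact_\tau^{\max}(X,L^d)}{h^0(X,L^d)}\le\frac{\lambda_j}{\binom{j+r}{r}} .
\]
As $j\to\infty$ the right side tends to $\tau/\kappa$, by Lemma~\ref{lambdalem}. Together with (a), this proves (b).
\end{proof}

\subsection{Forms of large degree.}\label{formsec}

On projective space a single point suffices for the upper bound, as in \cite{BR}, and we obtain an error term.

\begin{theorem}[\textsc{Cactus rank of a general form}]\label{formthm}
Let $r\ge3$.
\begin{enumerate}[(a)]
\item For all $d\ge1$,
\[
\frac1{2^{r-1}}\binom{d+r}{r}\le\cact(r,d)\le N(r,d).
\]
For fixed $r$, both bounds equal $d^{\,r}/(2^{r-1}r!)+O(d^{\,r-1})$.
\item If $r\ge4$, there is a constant $\delta>0$, depending only on $r$, such that every shortest scheme apolar to a general form of degree $d$ has a point of length at least $\delta d^{\,r}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The lower bound in (a) is Theorem~\ref{cactusthm}(a). Taylor expansion at a point identifies $H^0(\PP^r,\mathcal O(d))$ with $R/\m^{d+1}$. So every form equals $\phi_{p,f}$ for some $f\in\DD_{\le d}$. Lemma~\ref{lambdalem} now gives the upper bound and the asymptotics.

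For (b), a shortest apolar scheme yields an expression \eqref{sumeq} in which $n'=\sum n_i\le N(r,d)$, and each $n_i$ is at most the length of the scheme at $p_i$. A general form avoids the finitely many sets of such sums that are not dense. By Lemma~\ref{paramlem} and \eqref{losseq},
\[
\binom{d+r}{r}\le2^{r-1}n'-c\sum_in_i^{1-1/r}.
\]
Hence $n'\ge d^{\,r}/(2^{r-1}r!)$ and $\sum_in_i^{1-1/r}=O(d^{\,r-1})$. Since $\sum_in_i^{1-1/r}\ge n'(\max_in_i)^{-1/r}$, the claim follows.
\end{proof}

\begin{example}
(a) Let $r=4$ and $d=101$. The catalecticant bound in \eqref{knowneq} is $316251$, and the generic Waring rank is $956046$. Theorem~\ref{formthm} gives
\[
597529\le\cact(4,101)\le632502 .
\]

(b) Theorem~\ref{cactusthm} applies to Segre--Veronese varieties, for which upper bounds were given in \cite{BBG}. For instance, let $r\ge3$. A general form of multidegree $(d,\ldots,d)$ on $(\PP^1)^r$ has cactus rank asymptotic to $d^{\,r}/2^{r-1}$.
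\end{example}

\subsection{Forms in many variables.}\label{manysec}

When $d$ is fixed and $r$ grows, the lower bound in Theorem~\ref{formthm} is weak. In this range we use the Koszul flattenings of J.~M.~Landsberg and G.~Ottaviani \cite{LO}. That these bound the cactus rank is a case of a theorem of M.~Ga\l\k{a}zka \cite{Ga}; we include the short proof. What we add is a form of arbitrary odd degree on which they have nearly maximal rank.

\begin{theorem}\label{manythm}
For fixed $d\ge2$ we have $\lim_{r\to\infty}\cact(r,d)/N(r,d)=1$.
\end{theorem}

\begin{proof}
For even $d$ this follows from \eqref{knowneq}. Let $d=2k+1$, so that $N(r,d)\sim2r^k/k!$. Let $T$ be the homogeneous coordinate ring of $\PP^r$. Fix $p\ge1$ and variables $u_0,\ldots,u_{2p}\in T_1$, and let $E=\kk^{2p+1}$ have basis $e_0,\ldots,e_{2p}$. For $F\in T_d^*$, define
\[
\Phi_F:\Lambda^pE\otimes T_k\to\Lambda^{p+1}E\otimes T_k^*,\qquad w\otimes a\mapsto\sum_i(e_i\wedge w)\otimes F(u_ia\,\cdot\,).
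\]

Suppose that $Z$ is apolar to $F$ and has length $n$. After trivializing $\mathcal O_Z(1)$, the map $\Phi_F$ factors through the Koszul differential $\Lambda^pE\otimes\mathcal O_Z\to\Lambda^{p+1}E\otimes\mathcal O_Z$ of the functions $u_i$. Adding a general constant to $u_0$ makes it a unit. The Koszul complex is then exact, and this differential has rank $\binom{2p}{p}n$. By semicontinuity,
\begin{equation}\label{koszuleq}
\rk\Phi_F\le\binom{2p}{p}\cact(F).
\end{equation}

Now choose $t=\lfloor(r-2p)/(p+1)\rfloor$ disjoint groups of $p+1$ variables each, disjoint from the $u_i$. Identify the span of each group with $B=\kk^{p+1}$. Choose $v_0,\ldots,v_{2p}\in B^*$ such that any $p+1$ of them are independent. Let $q_i$ be the divided power quadric with $q_i(bb')=v_i(b)v_i(b')$, and let $q$ be one whose bilinear form is non-degenerate. We write $q_i^{(s)}$ and $q^{(s)}$ for these quadrics in the $s$-th group of variables. Put
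\[
F=\sum_{i=0}^{2p}U_i\sum_{s_1<\cdots<s_k}q_i^{(s_1)}q^{(s_2)}\cdots q^{(s_k)},
\]
where $U_i$ is the variable dual to $u_i$.

Let $T'\subset T_k$ be spanned by the products of $k$ variables taken from $k$ different groups. It is a direct sum of $\binom tk$ copies of $B^{\otimes k}$. The bilinear form $F(u_i\,\cdot\,\cdot)$ on $T'$ is block diagonal, with blocks $q_i\otimes q^{\otimes(k-1)}$. So the restriction of $\Phi_F$ to $\Lambda^pE\otimes T'$, followed by restriction of functionals to $T'$, is isomorphic to a direct sum of copies of
\[
\Lambda^pE\otimes B\to\Lambda^{p+1}E\otimes B^*,\qquad w\otimes b\mapsto\sum_iv_i(b)\,(e_i\wedge w)\otimes v_i .
\]
This map is injective. Indeed, let $\sum_Je_J\otimes b_J$ lie in its kernel, where $|J|=p$. For each set $J'$ of size $p+1$ we get $\sum_{i\in J'}\pm v_i(b_{J'\setminus\{i\}})\,v_i=0$, and all the coefficients vanish by independence. Thus $v_i(b_J)=0$ for the $p+1$ indices $i\notin J$, and so $b_J=0$.

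Hence $\rk\Phi_F\ge\binom{2p+1}{p}\dim_\kk T'$ for this $F$, and therefore for a general form. By \eqref{koszuleq},
\[
\cact(r,d)\ge\frac{2p+1}{p+1}\binom tk(p+1)^k\sim\frac{2p+1}{p+1}\cdot\frac{r^k}{k!}\qquad(r\to\infty).
\]
Since $p$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Questions and open problems.}\label{questionsec}

\begin{question}[Exact cactus rank]
Fix $r\ge4$. Is $\cact(r,d)=N(r,d)$ for all large odd $d$? Theorem~\ref{formthm} leaves a gap of order $d^{\,r-1}$. Does $\cact(r,d)/N(r,d)$ tend to one when $r$ and $d$ grow together? Neither of our two arguments reaches that range.
\end{question}

\begin{question}[The largest component]
Let $r\ge4$ and $n=2\binom{k+r}{r}$, with $k$ large. Is the maximal dimension of $\Hilb^n_{\Gor}(\mathbb A^r)$ attained by the compressed algebras of socle degree $2k+1$? Theorem~\ref{errorthm} shows that they come within $O(n^{1-1/r})$ of it.
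\end{question}

\begin{question}[Tangent spaces]
At an AG algebra $R/I$ of length $n$, the tangent space to the Hilbert scheme is dual to $I/I^2$. By Lemma~\ref{productlem} it has dimension at most $(2^r-1)n$. For $r\ge3$, is its dimension always at most $(2^{r-1}-1)n$?
\end{question}

\begin{question}[Unbounded type]
Can Lemma~\ref{slicelem} be refined, when $\tau$ grows with $n$, so as to determine the leading constant in $\dim\Hilb^n(\mathbb A^r)$?
\end{question}

\begin{thebibliography}{BJMR}
\small
\bibitem[AH1]{AH1} J. Alexander and A. Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. 4 (1995), 201--222.
\bibitem[AH2]{AH2} J. Alexander and A. Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. 140 (2000), 303--325.
\bibitem[BBG]{BBG} E. Ballico, A. Bernardi, and F. Gesmundo, \emph{A note on the cactus rank for Segre--Veronese varieties}, J. Algebra 526 (2019), 6--11.
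\bibitem[BJMR]{BJMR} A. Bernardi, J. Jelisiejew, P. Macias Marques, and K. Ranestad, \emph{On polynomials with given Hilbert function and applications}, Collect. Math. 69 (2018), 39--64.
\bibitem[BR]{BR} A. Bernardi and K. Ranestad, \emph{On the cactus rank of cubic forms}, J. Symbolic Comput. 50 (2013), 291--297.
\bibitem[Bri]{Bri} J. Brian\c{c}on, \emph{Description de $\Hilb^n\mathbb C\{x,y\}$}, Invent. Math. 41 (1977), 45--89.
\bibitem[BI]{BI} J. Brian\c{c}on and A. Iarrobino, \emph{Dimension of the punctual Hilbert scheme}, J. Algebra 55 (1978), 536--544.
\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay Rings}, revised edition, Cambridge University Press, 1998.
\bibitem[BB]{BB} W. Buczy\'nska and J. Buczy\'nski, \emph{Secant varieties to high degree Veronese reembeddings, catalecticant matrices and smoothable Gorenstein schemes}, J. Algebraic Geom. 23 (2014), 63--90.
\bibitem[CJN]{CJN} G. Casnati, J. Jelisiejew, and R. Notari, \emph{Irreducibility of the Gorenstein loci of Hilbert schemes via ray families}, Algebra Number Theory 9 (2015), 1525--1570.
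\bibitem[Ga]{Ga} M. Ga\l\k{a}zka, \emph{Vector bundles give equations of cactus varieties}, Linear Algebra Appl. 521 (2017), 254--262.
\bibitem[I1]{I1} A. Iarrobino, \emph{Punctual Hilbert schemes}, Mem. Amer. Math. Soc. 10 (1977), no. 188.
\bibitem[I2]{I2} A. Iarrobino, \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. 285 (1984), 337--378.
\bibitem[I3]{I3} A. Iarrobino, \emph{Associated graded algebra of a Gorenstein Artin algebra}, Mem. Amer. Math. Soc. 107 (1994), no. 514.
\bibitem[IK]{IK} A. Iarrobino and V. Kanev, \emph{Power Sums, Gorenstein Algebras, and Determinantal Loci}, Lecture Notes in Math. 1721, Springer, 1999.
\bibitem[IM]{IM} A. Iarrobino and P. Macias Marques, \emph{Symmetric decomposition of the associated graded algebra of an Artinian Gorenstein algebra}, arXiv:1812.03586.
\bibitem[Je]{Je} J. Jelisiejew, \emph{Open problems in deformations of Artinian algebras, Hilbert schemes and around}, arXiv:2307.08777.
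\bibitem[LO]{LO} J. M. Landsberg and G. Ottaviani, \emph{New lower bounds for the border rank of matrix multiplication}, Theory Comput. 11 (2015), 285--298.
\bibitem[Le]{Le} C. Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. 4 (1960), 63--86.
\bibitem[LW]{LW} L. H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. 55 (1949), 961--962.
\bibitem[Lu]{Lu} E. Lutwak, \emph{Dual mixed volumes}, Pacific J. Math. 58 (1975), 531--538.
\bibitem[RS]{RS} K. Ranestad and F.-O. Schreyer, \emph{On the rank of a symmetric form}, J. Algebra 346 (2011), 340--342.
\bibitem[Te]{Te} B. Teissier, \emph{Sur une in\'egalit\'e \`a la Minkowski pour les multiplicit\'es}, Ann. of Math. 106 (1977), 38--44.
\end{thebibliography}

\end{document}
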